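\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\la{\lambda}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}
\newcommand\cK{\mathcal{K}}
\newcommand\cF{\mathcal{F}}
\newcommand\Lb{\mathcal{L}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\swapnumbers \theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
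\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\title[Infinite torsion in Chow groups of twisted flags]{Isogenies, reduced norms and infinite torsion in the Chow groups of twisted flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\section*{Introduction}

Let $X$ be a twisted flag variety over a field. By theorems of Quillen and Panin, $K_0(X)$ is a free abelian group of finite rank. The Chow group $\CH^i(X)$ maps onto the $i$th quotient of the topological filtration on $K_0(X)$, and the Chern class map $c_i$ inverts this surjection up to the factor $\pm(i-1)!$. Hence $\CH^i(X)$ is finitely generated for $i\le 2$, and its torsion has finite exponent for every $i$. For flag varieties twisted by a cocycle of a split simply connected group, this exponent was estimated by means of the $\gamma$-filtration in \cite{GZ}, \cite{BNZ} and \cite{BZZ}. Such estimates leave open whether the torsion is finite, that is, whether the Chow ring is finitely generated.

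\smallbreak

We prove that it need not be, even over a field of rational functions with complex coefficients. Our first result (Theorem~\ref{thm:SB}) is that \emph{there is a tensor product of three quaternion algebras over $\CC(x_1,\ldots,x_5)$ whose Severi--Brauer variety has infinite $2$-torsion in $\CH^3\oplus\CH^4$}. The corresponding variety of complete flags then has infinite torsion in $\CH^4$. Our second result (Theorem~\ref{thm:spin}) concerns the varieties studied in \cite{BNZ}: \emph{for every $n\ge 23$ there is a $\Spin_n$-torsor over $\CC(x_1,\ldots,x_7)$ whose variety of Borel subgroups has infinite $2$-torsion in $\CH_0$}. Both statements remain true over the function field of any complex variety of dimension at least $5$, respectively at least $7$.

\smallbreak

The closest earlier result is due to Karpenko and Merkurjev \cite{KM}, who constructed a quadric with infinite torsion in $\CH^4$ over a suitable field. Merkurjev \cite{Me1} found a Severi--Brauer variety whose Chow group does not inject into the graded Grothendieck group, and Chernousov and Merkurjev \cite{CM} found twisted flag varieties with nonzero torsion in $\CH_0$. To our knowledge, infinite torsion was not known for a Severi--Brauer variety over any field, nor for any twisted flag variety over a field finitely generated over an algebraically closed one.

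\smallbreak

Both results come from one algebra $A$, for which the group of $\la$ with $(\la)\cup[A]=0$ is infinite modulo squares and reduced norms. This quotient and its relation to Chow groups were studied in \cite{Me1}, where it was shown to be nontrivial in general by using the triquadratic extensions of \cite{STW}. Our new elements are attached to the curves isogenous to a fixed elliptic curve, and we tell them apart by the action of the automorphisms of $\CC$. The idea of separating isogeny translates of a cycle by the ramification of their fields of definition goes back to Nori \cite{No}; see also \cite{Sc} and \cite{To}. Relations supported on isogenous fibres appear in \cite{Mi}.

\smallbreak

Section 1 introduces the two groups to be compared. In section 2 we show that a certain function on an elliptic surface is not a triquadratic norm modulo squares. Section 3 collects three facts about isogenies of odd degree. In section 4 we construct $A$ and prove that the quotient is infinite. Sections 5 and 6 deduce the results on Severi--Brauer varieties and on twisted Spin-flags, and section 7 passes to arbitrary function fields.

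%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Two groups of norms}

All base fields below contain $\overline{\QQ}$, so that $-1$ and $2$ are squares. We write $H^n(F)$ for Galois cohomology with coefficients in $\ZZ/2$, and $(\la)\in H^1(F)$ for the class of $\la\in F^\times$. The quaternion algebra $(a,b)$ has class $(a)\cup(b)$. By the Merkurjev--Suslin theorem, $H^3(F)$ injects into $H^3(F,\QQ/\ZZ(2))$.

\begin{dfn}
For a central simple $F$-algebra $A$ of exponent dividing $2$ we put
$$
R(A)=\{\la\in F^\times\mid (\la)\cup[A]=0\in H^3(F)\}
\text{ and }
S(A)=F^{\times 2}\cdot\Nrd(A^\times).
$$
\end{dfn}

The group $\Nrd(A^\times)$ is generated by the norms from the finite splitting fields of $A$. Hence $S(A)$ depends only on the Brauer class, $S(A)\subseteq R(A)$, and
\begin{equation}\label{normS}
N_{L/F}(S(A_L))\subseteq S(A)\quad\text{for every finite extension }L/F.
\end{equation}

The case of index at most $4$ is classical.

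\begin{lem}\label{biquat}
Let $B$ be a tensor product of two quaternion algebras over $F$, and let $q_B$ be an Albert form of $B$.

(i) The groups $R(B)$ and $S(B)$ coincide, and consist of the $\la$ such that $\langle 1,-\la\rangle\otimes q_B$ is hyperbolic.

(ii) If $h\in F^\times$ and $h^2\in\Nrd(B^\times)$, then $h$ is a product of norms from finite extensions $L/F$ with $\ind B_L\le 2$.
\end{lem}

\begin{proof}
By \cite[Prop.~16.6]{KMRT} the group of similarity factors of $q_B$ is $S(B)$, and its group of spinor norms is $\{h\mid h^2\in\Nrd(B^\times)\}$.

The $12$-dimensional form $\langle 1,-\la\rangle\otimes q_B$ lies in $I^3$ and has Arason invariant $(\la)\cup[B]$. This invariant is injective on $I^3/I^4$. So (i) follows from the Arason--Pfister theorem, by which a form of dimension less than $16$ in $I^4$ is hyperbolic.

For (ii), recall that $q_B$ is isotropic over $L$ if and only if $\ind B_L\le 2$. We may assume that $q_B$ is anisotropic over $F$. A product of two of its values is a norm from the discriminant extension of a binary subform, and this subform becomes isotropic there.
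\end{proof}

In index $8$ we will bound $S(A)$ by the following form of a standard valuation argument.

\begin{lem}\label{valuation}
Let $v$ be a valuation on $F$, trivial on $\QQ$, with value group $\Gamma$ and residue field $F_v$. Let $A=(a_1,b_1)\otimes(a_2,b_2)\otimes(a_3,b_3)$. Assume that the $a_i$ are units whose residues $\bar a_i$ are independent modulo squares, and that the $v(b_i)$ are independent in $\Gamma/2\Gamma$. Then the residue of any unit in $S(A)$ is the product of a square and a norm from $F_v(\sqrt{\bar a_1},\sqrt{\bar a_2},\sqrt{\bar a_3})$.
\end{lem}

\begin{proof}
The valuation extends uniquely to the maximal subfield $K=F(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$ of $A$, with the same value group. Let $j_i\in A$ be the standard generators with $j_i^2=b_i$. For $\gamma\in\{0,1\}^3=(\ZZ/2)^3$ put $j_\gamma=\prod j_i^{\gamma_i}$ and $w_\gamma=\frac12\sum\gamma_iv(b_i)$. The reduced norms of the $j_\gamma$ and of the elements of $F^\times$ are squares.

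Let $g=\sum c_\gamma j_\gamma\in A^\times$ with $c_\gamma\in K$. The values $v(c_\gamma)+w_\gamma$ of the nonzero terms are distinct. After multiplying $g$ by some $j_\gamma^{-1}$ and by an element of $F^\times$, we may assume that $v(c_0)=0$ and that $v(c_\gamma)+w_\gamma>0$ for $\gamma\ne 0$.

Now $\Nrd(g)$ is the determinant of left multiplication by $g$ on the right $K$-vector space with basis $\{j_\epsilon\}$. The entry in position $(\gamma+\epsilon,\epsilon)$ has value
$$
(v(c_\gamma)+w_\gamma)+(w_\epsilon-w_{\gamma+\epsilon}),
$$
and the diagonal entries are the conjugates of $c_0$. In each term of the determinant the second summands add up to zero. So every term except the diagonal one has positive value, and $\Nrd(g)$ is a unit whose residue is the norm of $\bar c_0$. If $h^2\Nrd(g)$ is a unit, then so is $h$, and the lemma follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

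\section{A pencil of elliptic curves}

The aim of this section is to exhibit an element that fails the condition of Lemma~\ref{valuation}.

\smallbreak

For $s\ne 0,1$ in any base field consider the elliptic curve
$$
E_s\colon\ w^2=z(z^2+2z+s)
$$
with origin $O$ and with the point $T=(0,0)$ of order $2$. Let $k$ be an algebraically closed field containing two elements $\tau_1,\tau_2$ that are algebraically independent over $\QQ$. In $L=k(r)$ we put
\begin{equation}\label{uab}
u=r^2+3,\qquad a=r(r-\tau_1),\qquad b=r(r-\tau_2),
\end{equation}
and we let $M=L(\sqrt a,\sqrt b)$ and $E=E_u$. The inertia groups of $M/L$ at $r=0,\tau_1,\tau_2$ are the three subgroups of order $2$ of $\Gal(M/L)$. At these three places $u$ and $1-u$ are units, so $E$ has good reduction there.

\smallbreak

The next proof differentiates a section with respect to a parameter, as in Manin's method \cite{Ma}.

\begin{lem}\label{MW}
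We have $E(M)=E(L)$. Hence $\Pic(E)\to\Pic(E_M)$ is an isomorphism.
\end{lem}

\begin{proof}
Let $c$ be one of the polynomials $a$, $b$, $(r-\tau_1)(r-\tau_2)$. We first show that there is no $z\in L$ with
$$
\Phi:=z(z^2+2z+u)\in c\cdot L^{\times 2}.
$$
Suppose there is one. Choose a derivation $\partial$ of $k$ such that $\partial\tau\ne 0$ for one root $\tau$ of $c$ and $\partial\tau'=0$ for the other root $\tau'$. Extend it to $L$ by $\partial r=0$, and then termwise to the field of Puiseux series at any point $p\in k\cup\{\infty\}$. If $p=\infty$ or $\partial p=0$, then $\partial$ does not lower orders at $p$. Otherwise it preserves $k[[r-p]]$ and lowers every nonzero order by exactly $1$.

In particular $\partial\Phi\ne 0$, since $\ord_\tau\Phi$ is odd. As $\partial u=0$, this gives $\partial z\neq 0$. We estimate the orders of the function $\Psi=(\partial z)^2/\Phi\in c\cdot L^{\times 2}$.

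The roots $e_1=0$ and $e_{2},e_3=-1\pm\sqrt{1-u}$ of the cubic are algebraic over $\QQ(r)$. So $\partial z=\partial(z-e_i)$ for each $i$. Put $o_i=\ord_p(z-e_i)$. If $p=\infty$ or $\partial p=0$, then
$$
\ord_p\Psi\ge 2\max o_i-(o_1+o_2+o_3)\ge-\min o_i.
$$
For finite $p$ one of $e_2,e_3$ is a unit, so $\min o_i\le 0$ and $\ord_p\Psi\ge 0$. At $\tau'$ the order is odd, hence at least $1$. At $\infty$ the root $e_2$ has order $-1$, so $\ord_\infty\Psi\ge 1$.

If $\partial p\ne 0$, then $p$ is transcendental over $\QQ$, and the $e_i$ are power series with distinct constant terms. If all $o_i$ vanish, then $\ord_p\Psi\ge 0$. Otherwise the $o_i$ are $n,0,0$ or $-n,-n,-n$ for some $n\ge1$, and in both cases $\ord_p\Psi\ge n-2$. Here $n$ is even unless $p=\tau$.

Thus $\Psi$ has at most one pole, which is simple, and at least two zeros. This contradiction proves the claim.

\smallbreak

Now let $P\in E(M)$. For a character $\chi$ of $\Gal(M/L)$ put $P_\chi=\sum_\gamma\chi(\gamma)\gamma P$. If $\chi\ne1$ and $2P_\chi\ne O$, then $P_\chi$ has coordinates $z\in L$ and $w\in\sqrt c\cdot L^\times$ for one of the three $c$, which we have just excluded. Hence $8P=2\sum_\chi P_\chi$ lies in $E(L)$. It follows that $L(P)/L$ is unramified at all places of good reduction. As $L(P)\subseteq M$, we get $L(P)=L$.
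\end{proof}

Let $C$ be the elliptic curve over $L$ with function field $L(x,\eta)$, where
\begin{equation}\label{curveC}
x\eta^2=(x-1)^2-u.
\end{equation}
The divisor of $x$ is twice the difference of two rational points. So $\sqrt x$ defines an \'etale double cover of $C$. Let $\sigma$ be its involution, and put $f=x-1+\eta\sqrt x$. Then
$$
f\cdot\sigma f=u\quad\text{and}\quad 2x=f+2+u/f.
$$
Hence $(z,w)=(f,f\sqrt{2x})$ identifies the cover with $E$. We denote it by $\pi\colon E\to C$. We have $\dv(f)=2(T)-2(O)$. The involution $\sigma$ interchanges $T$ and $O$, so $(T)+(O)$ is the pull-back of a rational point of $C$.

\begin{prop}\label{notnorm}
The element $u$ is not the product of a square in $L(C)$ and a norm from $M(E)=L(C)(\sqrt x,\sqrt a,\sqrt b)$.
\end{prop}

\begin{proof}
Suppose that $uh^2$ is the norm of $m\in M(E)^\times$. Then $N_{M(E)/L(E)}(m)/(fh)$ has norm $1$ in $L(C)$. By Hilbert's Theorem 90,
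$$
N_{M(E)/L(E)}(m)=f\,g\,g_0^2\quad\text{with } g\in L(C)^\times,\ g_0\in L(E)^\times.
$$
On $C$ write $\dv(g)=2D+\Delta$, where $\Delta$ is a sum of distinct closed points. If $\nu\colon E_M\to E$ is the projection, then
$$
\nu_*\dv(m)=2H+\pi^*\Delta,\quad\text{where } H=(T)-(O)+\pi^*D+\dv(g_0).
$$
Every point of $\pi^*\Delta$ has odd multiplicity in $\nu_*\dv(m)$, so its residue field contains $M$. In particular $\pi^*\Delta=\nu_*\Delta_1$ for a divisor $\Delta_1$ on $E_M$, and $\Theta=\dv(m)-\Delta_1$ satisfies $\nu_*\Theta=2H$.

\smallbreak

We claim that $[H]=2[\Theta]$ in $\Pic(E_M)=\Pic(E)$. Let $P$ be a closed point of $E$ with $n$ points above it. By Lemma~\ref{MW} these conjugate points all have the same class $p$, and $[P]=np$. If their multiplicities in $\Theta$ add up to $d$, then $P$ has multiplicity $2d/n$ in $H$. So $P$ contributes $2dp$ to $[H]$, while the points above it contribute $dp$ to $[\Theta]$. This proves the claim.

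Since $\dv(f)$ is even, $f$ defines a class in $H^1_{\text{\'et}}(E,\ZZ/2)$. It therefore has a value $f(P)\in L(P)^\times/L(P)^{\times2}$ at every closed point. By Weil reciprocity, $P\mapsto N_{L(P)/L}f(P)$ defines a homomorphism
$$
\varepsilon\colon\Pic(E)\to L^\times/L^{\times 2}.
$$
As $f\cdot\sigma f=u$, we have $\varepsilon(\pi^*D')=u^{\deg D'}$ for every divisor $D'$ on $C$. By the claim, $1=\varepsilon(H)=u^{1+\deg D}$. So $\deg D$ is odd, and $\deg\Delta\equiv 2\pmod 4$.

\smallbreak

Hence some point $P$ of $\Delta$ has degree not divisible by $4$. Its residue field does not contain $M$, but the residue field of a point of $E$ above it does. It follows that $L_1=L(P)\cap M$ is quadratic over $L$, that $[L(P):L_1]$ is odd, that $x(P)\ne0,\infty$, and that
$$
L(P)\cdot M=L(P)\big(\sqrt{x(P)}\big).
$$
Some place of $L_1$ above $0$, $\tau_1$ or $\tau_2$ ramifies in $M$. It extends to a place $v$ of $L(P)$ with odd ramification index, and $v$ ramifies in $L(P)\cdot M$. So $v(x(P))$ is odd.

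On the other hand, $u$ and $1-u$ are units at $v$. Thus $(x(P)-1)^2-u$ has value $0$ if $v(x(P))>0$, and value $2v(x(P))$ if $v(x(P))<0$. By \eqref{curveC}, $v(x(P))$ is even, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Isogenies of odd degree}

We now turn to the curves $E_s$ with $s\in\CC\setminus\{0,1\}$. Put
$$
\delta_s(z)=z+2+s/z,
$$
so that $(w/z)^2=\delta_s(z)$ on $E_s$.

\begin{dfn}
We write $s\sim s'$ if there is an isogeny $E_s\to E_{s'}$ of odd degree that maps $T$ to $T$.
\end{dfn}

The dual isogeny shows that this relation is symmetric.

\begin{lem}\label{squares}
If $s\sim s'$, there is a nonconstant $z'\in\CC(z)$ such that $z'/z$ and $\delta_{s'}(z')/\delta_s(z)$ are squares in $\CC(z)$.
\end{lem}

\begin{proof}
Let $\varphi$ be the isogeny, and let $z',w'$ be the pull-backs of the coordinates of $E_{s'}$. As $\varphi$ commutes with $-1$, both $z'$ and $w'/w$ lie in $\CC(z)$. This proves the second assertion.

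We have $\dv(z')=2\varphi^*((T)-(O))$. The divisor $\varphi^*((T)-(O))$ is linearly equivalent to $(T)-(O)$, because the dual isogeny maps $T$ to $T$. So $z'/z$ is a square in $\CC(E_s)$. In $\CC(z)$ it is therefore a square or $\delta_s(z)$ times a square. The second case is impossible, since at $z=\infty$ the function $z'/z$ has order $0$ and $\delta_s(z)$ has order $-1$.
\end{proof}

\begin{lem}\label{split}
Let $s\sim s'$ and $\delta=\delta_s(z)$. The quaternion algebra $(x\delta,z\delta)$ splits over every extension of $\CC(x,z)$ that contains a solution $\eta$ of
$$
x\delta\eta^2=(x-1)^2-s'.
$$
\end{lem}

\begin{proof}
By Lemma~\ref{squares} we may replace $z,\delta$ by $z',\delta_{s'}(z')$ after rescaling $\eta$. So we may assume that $s=s'$. Since $z\delta=z^2+2z+s$, we have
$$
(x-z-1)^2-x\delta\eta^2-z\delta+2xz=0.
$$
Thus the norm form $\langle1,-x\delta,-z\delta,xz\rangle$ is isotropic.
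\end{proof}

An elliptic curve with a point $T$ of order $2$ can be written as $w^2=z(z^2+\alpha z+\beta)$ with $T=(0,0)$. The invariant $4\beta/\alpha^2$ classifies such pairs over an algebraically closed field. It equals $s$ for $(E_s,T)$, and it is infinite only if $j=1728$. In particular, if $s\sim s'$, then each of $s,s'$ is algebraic over the field generated by the other.

\begin{lem}\label{hecke}
Let $k_0\subset\CC$ be an algebraically closed subfield, let $s\in\CC\setminus k_0$, and let $K\subset\CC$ be a finite extension of $k_0(s)$. Then there is $s'\sim s$ such that $s'-3$ is not a square in $K(s')$.
\end{lem}

\begin{proof}
The curve $E_3$ has $j$-invariant $4000/9$, so it has no complex multiplication. For an odd prime $\ell$ choose a subgroup $H\subset E_3$ of order $\ell$. Then $(E_3/H,T)\simeq(E_c,T)$ for some $c\in\overline\QQ\setminus\{0,1\}$. Different primes $\ell,\ell'$ give different values of $c$, since $E_3$ has no endomorphism of degree $\ell\ell'$. We may therefore choose $\ell$ so that $K/k_0(s)$ is unramified at $s=c$. Then $K$ embeds in $k_0((s-c))$ over $k_0(s)$.

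Regard $E_s$ as an elliptic curve over $k_0[[s-c]]$. Its $\ell$-torsion is constant, so the kernel of the dual isogeny $E_c\to E_3$ lifts to a subgroup $H'$ of $E_s$. The quotient $(E_s/H',T)$ is isomorphic to $(E_{s'},T)$ for a power series $s'\in k_0[[s-c]]$ with constant term $3$.

In the same way $H$ lifts to the curve $E_y$ over $k_0[[y-3]]$, and $(E_y/H,T)\simeq(E_{\theta(y)},T)$ for some $\theta\in k_0[[y-3]]$ with constant term $c$. Substitute $y=s'$. Since $E_{s'}/H\simeq E_s/E_s[\ell]\simeq E_s$, compatibly with the points $T$, we get $\theta(s')=s$. So $s'-3$ divides $s-c$. It is thus a uniformizer, and not a square in $K(s')\subset k_0((s-c))$. Finally $s'$ is algebraic over $K$, and we embed $K(s')$ in $\CC$ over $K$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An algebra of degree 8}

In this section we construct an algebra $A$ over a rational function field such that $R(A)/S(A)$ is infinite.

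\smallbreak

Fix $\tau_1,\tau_2\in\CC$ algebraically independent over $\QQ$, and let $k_0\subset\CC$ be the algebraic closure of $\QQ(\tau_1,\tau_2)$. Fix $s\in\CC\setminus k_0$. Let $x,z,r,t_1,t_2$ be independent variables, put $\delta=\delta_s(z)$, and define $u,a,b\in\CC[r]$ by \eqref{uab}. Consider the field
$$
F=\CC(x,z,r,t_1,t_2)(\eta),\quad\text{where } x\delta\eta^2=(x-1)^2-u,
$$
and the $F$-algebras
\begin{equation}\label{defA}
Q=(x\delta,z\delta),\qquad B=(a,t_1)\otimes(b,t_2),\qquad A=Q\otimes B.
\end{equation}
We write $F_s$ and $A_s$ when the dependence on $s$ matters. The subfield $F_1=\CC(x,z,r,\eta)$ of $F$ is the function field of the conic
\begin{equation}\label{conic}
r^2+x\delta\eta^2=(x-1)^2-3
\end{equation}
over $\CC(x,z)$.

\begin{lem}\label{rational}
The field $F$ is purely transcendental of degree $5$ over $\CC$.
\end{lem}

\begin{proof}
Put $p=(x-1)^2-3$. If $\kappa^2=-2$, then $p=(x+\kappa)^2-2(1+\kappa)x$, so $(x,p)$ is split. Hence $(x\delta,p)\simeq(\delta,p)$, and the conic \eqref{conic} has the same function field as the conic $r^2+\delta\eta^2=p$. Over $\CC(z)$ the last equation defines a smooth quadric surface in the variables $x,r,\eta$, with the rational point $(1,\sqrt{-3},0)$. So $F_1$ is rational, and so is $F=F_1(t_1,t_2)$.
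\end{proof}

Let $\Omega$ be the set of $\rho\in\CC$ with $\rho^2+3\sim s$. Its elements are algebraic over $k_0(s)$.

\begin{lem}\label{inR}
For every $\rho\in\Omega$ we have $r-\rho\in R(Q)\cap R(B)\subseteq R(A)$.
\end{lem}

\begin{proof}
By Tsen's theorem $(r-\rho,a)$ and $(r-\rho,b)$ split over $\CC(r)$. So $r-\rho\in R(B)$.

Consider the class $(r-\rho)\cup[Q]\in H^3(F_1)$. On the smooth projective conic \eqref{conic} it can ramify only at a zero or a pole of $r-\rho$. At a zero we have $x\delta\eta^2=(x-1)^2-(\rho^2+3)$, so the residue field splits $Q$ by Lemma~\ref{split}. At a pole the residue field contains $\sqrt{x\delta}$, and again splits $Q$. So the class is unramified.

By a theorem of Suslin, every unramified class in $H^3(-,\QQ/\ZZ(2))$ of the function field of a conic comes from the base field; see \cite[Thm.~5 and Appendix~A]{KRS}. Here the base field $\CC(x,z)$ has cohomological dimension $2$. Hence the class vanishes.
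\end{proof}

\begin{lem}\label{notinS}
For every $\rho\in\Omega$ we have $(r-\rho)(r+\rho)\notin S(A)$.
\end{lem}

\begin{proof}
The product equals $u-s'$, where $s'=\rho^2+3$. Note that $s'\notin k_0$. By Lemma~\ref{squares}, with $s$ and $s'$ interchanged, there are $z_1,g\in\CC(z)$ such that $z_1$ is nonconstant, $z_1/z$ is a square and $\delta_s(z_1)=g^2\delta_{s'}(z)$. The substitution $z\mapsto z_1$, $\eta\mapsto\eta/g$ defines an embedding $F_s\to F_{s'}$ over $\CC(x,r,t_1,t_2)$, under which $A_s$ becomes $A_{s'}$. It therefore suffices to treat the case $s'=s$.

Extend the $s$-adic valuation of $k_0(s)$ to a valuation $v$ of $\CC$, with value group $\Gamma_0$ and residue field $k$. The field $k$ is algebraically closed and contains $k_0$. Take the Gauss extension of $v$ to $\CC(x,r)$, with residue field $k(x,r)$. Then extend $v$ to $\CC(x,r,z,t_1,t_2)$, with the lexicographically ordered value group $\Gamma_0\times\ZZ^3$, by sending $z,t_1,t_2$ to the standard basis of $\ZZ^3$. We have $0<v(z)<v(s)$, so $\delta$ is a unit with residue $2$.

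Now $\eta^2$ is a unit whose residue $((x-1)^2-u)/(2x)$ is not a square. So $v$ extends to $F$ with the same value group, and its residue field is the field $L(C)$ of section~2. Apply Lemma~\ref{valuation} with
$$
(a_1,a_2,a_3)=(x\delta,a,b)\quad\text{and}\quad(b_1,b_2,b_3)=(z\delta,t_1,t_2).
$$
The element $u-s$ is a unit with residue $u$. By Proposition~\ref{notnorm} it does not lie in $S(A)$.
\end{proof}

\begin{thm}\label{thm:RS}
The elements $r-\rho$, $\rho\in\Omega$, represent infinitely many classes in $R(A)/S(A)$.
\end{thm}

\begin{proof}
Suppose that every $r-\rho$ is congruent modulo $S(A)$ to one of $r-\rho_1,\ldots,r-\rho_n$, with $\rho_i\in\Omega$. Apply Lemma~\ref{hecke} to $K=k_0(s,\rho_1,\ldots,\rho_n)$, and let $\rho\in\Omega$ be a square root of $s'-3$. There is an automorphism $\sigma$ of $\CC$ that fixes $K(s')$ and sends $\rho$ to $-\rho$.

Since $\sigma$ fixes $s,\tau_1,\tau_2$, it extends to an automorphism of $F$ fixing $x,z,r,t_1,t_2,\eta$, and then to a semilinear automorphism of $A$. Hence it preserves $S(A)$. If $r-\rho\equiv r-\rho_i$ modulo $S(A)$, then applying $\sigma$ gives $r+\rho\equiv r-\rho_i$. So $(r-\rho)(r+\rho)\in S(A)$, contrary to Lemma~\ref{notinS}.
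\end{proof}

By Lemma~\ref{biquat}(i), the theorem implies in particular that $A$ is a division algebra.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Torsion in the Chow groups of Severi--Brauer varieties}

Following Merkurjev \cite{Me1}, we now turn elements of $R(A)/S(A)$ into torsion cycles by means of the Brown--Gersten--Quillen spectral sequence. We add an argument that bounds their codimension.

\smallbreak

Let $X$ be a smooth variety over a field $F$, and write $\bar X$ for $X$ over an algebraic closure $\bar F$. Let $\cM^p$ be the category of coherent sheaves on $X$ supported in codimension at least $p$. The localization sequences of this filtration give the spectral sequence \cite[\S7]{Qu}
$$
E_1^{p,-q}=K_{q-p}(\cM^p/\cM^{p+1}),\qquad E_2^{p,-q}=H^p(X,\cK_q)\Rightarrow K_{q-p}(X).
$$
Let $N^i(X)$ be the kernel of the surjection $\CH^i(X)=E_2^{i,-i}\to E_\infty^{i,-i}$. The composite of this surjection with the Chern class map $c_i$ is multiplication by $\pm(i-1)!$ \cite[Ex.~15.3.6]{Fu}. So $(i-1)!$ annihilates $N^i(X)$.

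For $n\ge2$ no nonzero differential arrives at $E_n^{1,-2}$, and the image of the differential leaving it is a subquotient of $N^{n+1}(X)$. Hence the $E_n^{1,-2}$ form a decreasing chain of subgroups of $H^1(X,\cK_2)$, and
\begin{equation}\label{index}
\big[H^1(X,\cK_2):E_n^{1,-2}\big]\le\prod_{i=3}^n|N^i(X)|.
\end{equation}

Now let $X$ be a twisted flag variety of inner type, with Tits map $\beta\colon\Pic(\bar X)\to\Br(F)$. Then $H^1(\bar X,\cK_2)=\Pic(\bar X)\otimes\bar F^\times$. By a theorem of Merkurjev \cite{Me2} (see also \cite[\S2]{Pe}), extension of scalars fits into an exact sequence
\begin{equation}\label{merk}
H^1(X,\cK_2)\to\Pic(\bar X)\otimes F^\times\to H^3(F,\QQ/\ZZ(2)),
\end{equation}
where the second map sends $\chi\otimes\la$ to $(\la)\cup\beta(\chi)$. For $X=\SB(A)$ with $A$ of exponent $2$, this gives a surjection $H^1(X,\cK_2)\to R(A)$.

\begin{prop}\label{segre}
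Let $A=Q_1\otimes Q_2\otimes Q_3$ be a tensor product of three quaternion algebras, and let $X=\SB(A)$. The image of $E_4^{1,-2}$ in $R(A)$ is contained in $S(A)$.
\end{prop}

\begin{proof}
Let $\alpha\in E_4^{1,-2}$ have image $\la$. By the construction of the spectral sequence, $\alpha$ lifts to $K_1(\cM^1/\cM^5)$. Let $\zeta$ be the image of a lift in
$$
K_1(\cM^0/\cM^5)=\varinjlim K_1(X\setminus Z),
$$
where $Z$ runs over the closed subsets of codimension at least $5$.

\smallbreak

We first compute $\zeta$ on $\bar X=\PP^7$. Put $h=1-[\cO(-1)]\in K_0(\bar X)$. For $\mu\in\bar F^\times$ the element $h^i\cdot\mu\in K_1(\bar X)$ comes from the constant $\mu$ on a linear subspace of codimension $i$. These constants represent all the elements of $H^i(\bar X,\cK_{i+1})=\bar F^\times$.

Let $1\le i\le3$, and take any element of $K_1(\cM^i/\cM^5)$ on $\bar X$. Its image in $E_1^{i,-i-1}$ is a cycle. After subtracting a suitable $h^i\cdot\mu$, this image is $d_1(y)$ for some $y\in K_2(\cM^{i-1}/\cM^i)$. Subtract also the boundary of $y$ in $K_1(\cM^i/\cM^5)$, which vanishes in $K_1(\cM^0/\cM^5)$. What remains comes from $K_1(\cM^{i+1}/\cM^5)$. Applying this for $i=1,2,3$, we find a closed subset $Z'\subset\bar X$ of codimension at least $4$ such that
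\begin{equation}\label{zeta}
\zeta=h\cdot\la+h^2\cdot\la_2+h^3\cdot\la_3\quad\text{in }K_1(\bar X\setminus Z').
\end{equation}
Here $\la$ may have to be inverted, depending on sign conventions, which does not affect the conclusion. The constants $\la_2,\la_3$ are uniquely determined by $\zeta$, as one sees by restricting to a general linear subspace of dimension $3$. They are therefore Galois invariant, and lie in $F^\times$.

\smallbreak

Consider the Segre embedding of $Y=\SB(Q_1)\times\SB(Q_2)\times\SB(Q_3)$ in $X$. We have $\dim Y+\dim Z'<7$, and $A^\times$ is Zariski dense in $\mathrm{GL}_8(\bar F)$. So after translating $Y$ by an element of $A^\times$, we may assume that $\zeta$ is defined on a neighbourhood of $Y$ and that $\bar Y$ misses $Z'$.

Let $J$ be the tautological bundle of right ideals on $X$. It is a right $A$-module, and $J\simeq\cO(-1)^{8}$ on $\bar X$. The functor $\cF\mapsto R\Gamma(Y,\cF\otimes J)$ induces a map $K_1(Y)\to K_1(A)$ that commutes with extension of scalars. Morita equivalence identifies $K_1(A_{\bar F})$ with $\bar F^\times$. Under this identification $K_1(A)\to K_1(A_{\bar F})$ is the reduced norm, and over $\bar F$ our map sends $[\cF]\cdot\mu$ to $\mu^{\chi(\bar Y,\cF(-1))}$.

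Since $\chi(\bar Y,\cO(-n))=(1-n)^3$, the Euler characteristics of $h^i\cdot[\cO(-1)]$ on $\bar Y$ are $1,-6,6$ for $i=1,2,3$. By \eqref{zeta}, the image of $\zeta|_Y$ in $K_1(A)$ has reduced norm $\la\la_2^{-6}\la_3^6$. Hence $\la\in S(A)$.
\end{proof}

\begin{thm}\label{thm:SB}
Let $A$ be the algebra \eqref{defA} over $F\simeq\CC(x_1,\ldots,x_5)$, and let $X=\SB(A)$. Then $\CH^3(X)\oplus\CH^4(X)$ has infinitely many elements of order $2$. The same holds for $\CH^4$ of the variety of Borel subgroups of $\mathrm{PGL}_1(A)$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:RS} and Proposition~\ref{segre}, the subgroup $E_4^{1,-2}$ has infinite index in $H^1(X,\cK_2)$. By \eqref{index} the group $N^3(X)\oplus N^4(X)$ is infinite. It is annihilated by $6$. It is also annihilated by $8$, because $X$ becomes a projective space over an extension of degree $8$. This proves the first assertion.

The variety of Borel subgroups is the bundle of complete flags in the tangent bundle of $X$. By the projective bundle theorem, its group $\CH^4$ contains $\CH^3(X)\oplus\CH^4(X)$.
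\end{proof}

\begin{rem}
Among powers of $2$ the index $8$ is the smallest possible. Indeed, the Severi--Brauer variety of a division algebra of degree at most $4$ has dimension at most $3$. Its groups $\CH^i$ with $i\le2$ are finitely generated, and its group $\CH_0$ is infinite cyclic \cite{CM}.
\end{rem}

Without a bound on the codimension, the conclusion of Theorem~\ref{thm:SB} depends only on the Tits algebras.

\begin{prop}\label{tits}
Let $F$ and $A$ be as in \eqref{defA}. Let $X$ be the variety of Borel subgroups of a semisimple $F$-group of inner type whose Tits map has image $\{0,[A]\}$. Then the torsion subgroup of $\CH^*(X)$ is infinite.
\end{prop}

\begin{proof}
Identify $\Pic(\bar X)$ with the weight lattice $\Lambda$, and the image of $\beta$ with $\ZZ/2$. By \eqref{merk} the composite
$$
H^1(X,\cK_2)\to\Lambda\otimes F^\times\xrightarrow{\beta\otimes 1}F^\times/F^{\times2}
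$$
has image $R(A)/F^{\times2}$. By \eqref{index} and Theorem~\ref{thm:RS}, it suffices to show that it maps $E_\infty^{1,-2}$ into $S(A)/F^{\times2}$.

An element of $E_\infty^{1,-2}$ is represented by a class in $K_1(X)$ that vanishes at the generic point. By Panin's theorem \cite{Pa}, $K_1(X)\simeq\bigoplus_wK_1(A_w)$, where the $A_w$ are the Tits algebras of the weights $\chi_w$ of the Steinberg basis. Over $\bar F$ the element $(g_w)$ becomes $\sum_w[\Lb(\chi_w)]\cdot\Nrd(g_w)$, where $\Lb(\chi_w)$ is the line bundle of $\chi_w$. If it vanishes at the generic point, this equals $\sum_w([\Lb(\chi_w)]-1)\cdot\Nrd(g_w)$, whose class in $\Lambda\otimes F^\times$ is $\sum_w\chi_w\otimes\Nrd(g_w)$. Applying $\beta\otimes 1$ leaves the product of those $\Nrd(g_w)$ for which $[A_w]=[A]$. This product lies in $S(A)$.
\end{proof}

\begin{ex}
A suitably scaled sum of the norm forms of the three factors of $A$ is Witt equivalent to an $8$-dimensional form with trivial discriminant and Clifford invariant $[A]$. Take this form or a nondegenerate $7$-dimensional subform, and add hyperbolic planes. Proposition~\ref{tits} then gives twisted flag varieties over $F$ with infinite torsion in all types $B_n$ $(n\ge3)$ and $D_n$ $(n\ge4)$. The algebras $M_m(A)$ and their symplectic involutions give the types $A_{8m-1}$ and $C_{4m}$.
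\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Zero-cycles on twisted Spin-flags}

For a flag variety twisted by a cocycle of a split simply connected group all Tits algebras are split, and the preceding section gives nothing. Here we detect $R(A)/S(A)$ by an invariant of zero-cycles instead.

\smallbreak

Let $B$ be a tensor product of two quaternion algebras over a field $K$, and let $t\in K^\times$. Let $X$ be a projective $K$-variety such that $t\in R(B_L)$ for every field extension $L/K$ with $X(L)\ne\emptyset$. For such $L$, we call $h\in L^\times$ \emph{admissible} if $th^2\in\Nrd(B_L^\times)$. Admissible elements exist by Lemma~\ref{biquat}(i). Let $\Sigma\subseteq K^\times$ be the subgroup generated by the norms from the finite extensions $L/K$ with
$$
X(L)\ne\emptyset\quad\text{and}\quad\ind B_L\le2.
$$

\begin{lem}\label{psi}
There is a homomorphism $\psi\colon\CH_0(X)\to K^\times/\Sigma$ with the following property. For every finite extension $L/K$, every morphism $\Spec L\to X$ and every admissible $h\in L^\times$, it sends the push-forward of $[\Spec L]$ to $N_{L/K}(h)$.
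\end{lem}

\begin{proof}
Let $L/K$ be finite with $X(L)\ne\emptyset$. By Lemma~\ref{biquat}(ii), an element of $L^\times$ whose square is a reduced norm of $B_L$ has its norm in $\Sigma$. This applies to the quotient of two admissible elements, and also to every square. So the formula defines a homomorphism $\psi$ on zero-cycles with the stated property.

It remains to show that $\psi$ kills the push-forward of $\dv(f)$, where $f$ is a rational function on a normal projective curve $D$ mapping to $X$. Choose an admissible $h\in K(D)^\times$. For a closed point $P\in D$, with valuation $v$, consider the tame symbol
$$
\partial_P=\pm\big(h^{v(f)}/f^{v(h)}\big)(P).
$$
We claim that $N_{K(P)/K}(\partial_P)\equiv\psi(P)^{v(f)}$ modulo $\Sigma$. If $\ind B_{K(P)}\le2$, both sides are trivial.

Otherwise $B_{K(P)}$ is a division algebra. Over the completion $K(P)((\varpi))$, every nonzero reduced norm is then $\varpi^{4m}$ times a unit whose residue is a reduced norm of $B_{K(P)}$. Applied to $th^2$, this shows that $v(h)=2m$ and that $h_0=(h/\varpi^{2m})(P)$ is admissible. Since $\partial_P$ is $h_0^{v(f)}$ times a square, the claim follows. By Weil reciprocity, $\prod_PN_{K(P)/K}(\partial_P)=1$.
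\end{proof}

We return to the field $F$ and the algebras $Q$, $B$, $A$ of \eqref{defA}, and put $K=F(y,t)$ for two new variables $y,t$. Let $n_Q$ be the norm form of $Q$, and let $c$ be a nonzero value of the Albert form $q_B$. The $14$-dimensional form $q_B\perp-c\langle1,-y\rangle\otimes n_Q$ is isotropic, hence Witt equivalent to a $12$-dimensional form $q$. Put
$$
\phi=\langle1,-t\rangle\otimes q.
$$
This is a $24$-dimensional form in $I^3(K)$. Its Witt class is the sum of the $12$-dimensional form $\langle1,-t\rangle\otimes q_B$ and a scaled $4$-fold Pfister form. By the Arason--Pfister theorem, $\phi$ is hyperbolic over an extension $L$ only if both summands are. Hence $\phi_L$ is hyperbolic if and only if
\begin{equation}\label{hyp}
(t)\cup[B]=0\in H^3(L)\quad\text{and}\quad(t)\cup(y)\cup[Q]=0\in H^4(L).
\end{equation}

Let $\mathrm{sp}\colon F((y))((t))^\times\to F^\times/F^{\times2}$ be the homomorphism given by taking the leading coefficient, first in $t$ and then in $y$.

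\begin{lem}\label{sigma}
Let $X$ be a projective $K$-variety such that \eqref{hyp} holds whenever $X(L)\ne\emptyset$. Then $\mathrm{sp}(\Sigma)\subseteq S(A)/F^{\times2}$.
\end{lem}

\begin{proof}
We use the following description twice. A finite extension of a Laurent series field $F'((t))$ has the form $L'((\varpi))$, where $L'/F'$ is finite and $t=\mu\varpi^e$ with $\mu\in L'^\times$. If $e$ is odd, we may take $\mu$ to be a square. The square classes of $L'((\varpi))$ are represented by the elements $d$ and $d\varpi$ with $d\in L'^\times$. Modulo squares, the norms of $d$ and $\varpi$ have leading coefficients $N_{L'/F'}(d)^e$ and $N_{L'/F'}(\mu)$.

\smallbreak

Put $F'=F((y))$. A norm from a finite extension of $K$ is a product of norms from the factors of its tensor product with $F'((t))$. So it suffices to treat norms from a finite extension $L=L'((\varpi))$ of $F'((t))$ that satisfies \eqref{hyp} and $\ind B_L\le2$. Then $\ind B_{L'}\le2$. Let $R'$ be the group of $\la\in L'^\times$ with
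$$
(\la)\cup[B]=0\quad\text{and}\quad(\la)\cup(y)\cup[Q]=0\quad\text{over }L'.
$$
If $e$ is odd, taking residues in \eqref{hyp} gives $R'=L'^\times$. If $e$ is even, \eqref{hyp} says that $\mu\in R'$. In both cases the leading coefficient of any norm from $L$ lies in $F'^{\times2}\cdot N_{L'/F'}(R')$.

\smallbreak

Now write $L'=L_0((\varpi_0))$ with $y=\mu_0\varpi_0^{e_0}$, and let $\la\in R'$ be $d$ or $d\varpi_0$, where $d\in L_0^\times$. We have $\ind B_{L_0}\le2$, so $A_{L_0}$ is Brauer equivalent to a product of two quaternion algebras. By Lemma~\ref{biquat}(i) and \eqref{normS}, it is enough to show that $\mathrm{sp}(N_{L'/F'}\la)$ is the norm of an element of $R(A_{L_0})$.

Suppose that $e_0$ is odd. Then $(\la)\cup(y)=(d)\cup(\varpi_0)$, so $d\in R(Q_{L_0})$. Moreover $d\in R(B_{L_0})$: this is clear if $\la=d$, and $B_{L_0}$ is split if $\la=d\varpi_0$. So $d\in R(A_{L_0})$, and $\mathrm{sp}(N_{L'/F'}\la)=N_{L_0/F}(d)$.

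Suppose that $e_0$ is even. If $\la=d$, then $\mathrm{sp}(N_{L'/F'}\la)=1$. If $\la=d\varpi_0$, taking residues shows that $B_{L_0}$ is split and that $\mu_0\in R(Q_{L_0})$. So $\mu_0\in R(A_{L_0})$, and $\mathrm{sp}(N_{L'/F'}\la)=N_{L_0/F}(\mu_0)$.
\end{proof}

\begin{thm}\label{thm:spin}
Let $n\ge23$, and let $X_0$ be the variety of Borel subgroups of the split group $\Spin_n$ over $K\simeq\CC(x_1,\ldots,x_7)$. There is a cocycle $\xi\in Z^1(K,\Spin_n)$ such that $\CH_0({}_\xi X_0)$ has infinitely many elements of order $2$.
\end{thm}

\begin{proof}
If $n$ is even, add hyperbolic planes to $\phi$ to reach dimension $n$. If $n$ is odd, do the same with a nondegenerate $23$-dimensional subform of $\phi$, scaled to have trivial discriminant. The resulting form has trivial discriminant and trivial Clifford invariant, so it comes from a cocycle $\xi\in Z^1(K,\Spin_n)$. The variety $X={}_\xi X_0$ has an $L$-point if and only if $\phi_L$ is hyperbolic, that is, if and only if \eqref{hyp} holds. Lemmas~\ref{psi} and \ref{sigma} give a homomorphism
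$$
\mathrm{sp}\circ\psi\colon\CH_0(X)\to F^\times/S(A).
$$

Let $\la\in F^\times$ lie in $R(Q)\cap R(B)$, and put $L=K(\sqrt{\la t})$. Over $L$ we have $(t)=(\la)$, so \eqref{hyp} holds. An $L$-point of $X$ gives a zero-cycle $P_\la$ of degree $2$. By Lemma~\ref{biquat}(i) there is $d\in F^\times$ with $\la d^2\in\Nrd(B^\times)$. The element $h=d\sqrt{\la t}/t$ satisfies $th^2=\la d^2$, so it is admissible. Its norm is $-d^2\la/t$. Therefore
$$
\mathrm{sp}(\psi(P_\la))=\la\quad\text{in }F^\times/S(A).
$$
By Lemma~\ref{inR} and Theorem~\ref{thm:RS}, the cycles $P_{r-\rho}$, $\rho\in\Omega$, represent infinitely many classes in $\CH_0(X)$. Their differences have degree zero. Since $X$ splits over a quadratic extension, these differences are annihilated by $2$.
\end{proof}

\begin{rem}
For these varieties $K_0$ and its $\gamma$-filtration are the same as in the split case \cite{BNZ}. So the bounds on the exponent of the torsion that are obtained from the $\gamma$-filtration have no counterpart for the order of the torsion of the Chow ring.
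\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Arbitrary function fields}

Since our examples are defined over rational function fields, they can be transported to any function field of large enough dimension.

\begin{cor}
Let $V$ be an irreducible complex variety. If $\dim V\ge5$, there is a Severi--Brauer variety of dimension $7$ over $\CC(V)$ with infinite $2$-torsion in $\CH^3\oplus\CH^4$. If $\dim V\ge7$ and $n\ge23$, there is a $\Spin_n$-torsor over $\CC(V)$ whose variety of Borel subgroups has infinite $2$-torsion in $\CH_0$.
\end{cor}

\begin{proof}
Chow groups do not change under purely transcendental extensions, and their $2$-torsion injects under extensions of odd degree. By Theorems~\ref{thm:SB} and \ref{thm:spin}, it suffices to find a dominant rational map $V\dashrightarrow\PP^m$ of odd degree, where $m=\dim V$.

We may assume that $V$ is projective, of degree $d$. If $d$ is odd, take a general linear projection. If $d$ is even, choose a linear space of codimension $m$ that meets $V$ transversally in $d$ smooth points, and a hyperplane in it that contains exactly one of them. The projection from this hyperplane has degree $d-1$.
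\end{proof}

\begin{rem}
The proofs work with $\CC$ replaced by any algebraically closed field of transcendence degree at least $3$ over $\QQ$. They do not cover function fields over $\overline\QQ$ or over number fields. Nor do they decide which of the two groups $\CH^3(X)$ and $\CH^4(X)$ in Theorem~\ref{thm:SB} has infinite torsion.
\end{rem}

\end{document}
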